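\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}

\title[Compactly supported anomalous Euler flows for all $p<3/2$]{Compactly supported 2D Euler flows with prescribed energy and vorticity in $H^p$ for all $p<3/2$}
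\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buck and Modena constructed compactly supported weak solutions of the planar Euler equations with prescribed smooth energy and vorticity in the real Hardy space $H^p$, $0<p<1$. We extend their theorem to the whole range $0<p<3/2$ in which it can hold. More generally, every positive $C^{0,\alpha}$ function is the energy of a compactly supported solution with vorticity in $C_tL^p_x$ for all $1\le p<1+\alpha/2$, and the exponent $1+\alpha/2$ cannot be increased. The solutions consist of infinitely many nested vortex layers, which perform a Nash twist on the multipole coefficients of the surrounding flow.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result and literature overview}

We study weak solutions $u:[0,1]\times\R^2\to\R^2$ of the incompressible Euler equations
\begin{equation}\label{euler}
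\partial_tu+\dv(u\otimes u)+\nabla P=0,\qquad \dv u=0 .
\end{equation}
We write $H^p$ for the real Hardy space, so that $H^p=L^p$ when $p>1$.

\begin{thm}[Main Theorem]\label{thm:main}
Let $p_0,\alpha\in(0,1]$ and let $e\in C^{0,\alpha}([0,1])$ be positive. Then \eqref{euler} has a solution $u\in C([0,1],L^2(\R^2))$ such that
\begin{enumerate}[(i)]
\item $u(t,\cdot)$ is supported in $B_1(0)$ for every $t$,
\item the linear and angular momenta of $u$ are constant,
\item $\int_{\R^2}|u|^2(t,x)\,dx=e(t)$ for every $t$,
\item $\curl u\in C([0,1],H^p(\R^2))$ for every $p$ with $p_0\le p<1+\frac\alpha2$.
\end{enumerate}
If two such profiles agree on $[0,t_0]$, the corresponding solutions can be chosen to agree on $[0,t_0]$.
\end{thm}

Theorem 1.1 of Buck and Modena \cite{BM2} is this statement for a fixed $p\in(0,1)$ and smooth $e$ with values in $[\frac12,1]$. We can now say exactly how far it extends.

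\begin{cor}
Let $0<p<\infty$. The conclusion of \cite[Theorem 1.1]{BM2} holds if and only if $p<3/2$. In particular, for $p<3/2$ there are two distinct compactly supported solutions with vorticity in $C_tH^p_x$, strictly decreasing energy and the same initial datum. Moreover, for no $\alpha\in(0,1]$ can $1+\frac\alpha2$ be replaced by a larger number in Theorem \ref{thm:main}.
\end{cor}
\begin{proof}
For existence take $\alpha=1$, and for nonuniqueness take two strictly decreasing profiles that agree only on $[0,\frac12]$. The negative statements follow from Lemma \ref{lem:energy}.
\end{proof}

The question behind these results is the following.

\smallskip
\noindent\textbf{Q}: \emph{How integrable can the vorticity be if the fluid is at rest outside a bounded set and its energy is prescribed at will?}
\smallskip

Bounded vorticity gives uniqueness \cite{Y}. Vorticity in $L^\infty_tL^{3/2}_x$ gives conservation of energy \cite{CCFS,CLNS}; see \cite{Hu} for a recent refinement. On the flexible side, intermittent convex integration reached $L^{1,\infty}$ in \cite{BC}, then $H^p$ with $2/3<p<1$ in \cite{BM1}, and all $p<1$ with compact support in \cite{BM2}. Bru\`e, Colombo and Kumar \cite{BCK} used moving dipoles to obtain non-conservative solutions on the torus for $p$ slightly above $1$ (about $1+\frac1{6500}$), and conjectured that such solutions exist for every $p<3/2$. Their scheme was adapted to measure and $L^1$ vorticity on the plane in \cite{DW,Li}. Our solutions can be placed on the torus, so Theorem \ref{thm:main} also implies that conjecture.

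Nonuniqueness alone does not stop at $3/2$. It was proved with a force by Vishik \cite{V}, and recently without force in \cite{Choi,Coi,HQSZ}. Those works do not prescribe the energy.

\subsection{Novelties and technical challenges}
We do not use the Reynolds-defect scheme of \cite{BM2}, and three problems need new solutions.
\begin{enumerate}
\item Near $p=3/2$, energy must pass from one scale to the next with essentially no loss in the exponents. We achieve this by a symplectic change of the Laurent coefficients of the flow, realized by steady vortex layers.
\item Every vortex generates a far field. To have compact support we must cancel all of these fields exactly and at all times.
\item The energy must be matched exactly, and the solution at time $t$ may depend only on the profile up to time $t$.
\end{enumerate}

\section{Comments on the proof of Theorem \ref{thm:main}}

\subsection{Holes and the exponent $3/2$}
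Our approximate solutions are exact outside countably many small discs, called holes. A hole with radius $\rho$ and velocity scale $U$ has cost $\rho^{2-p}U^p$, the natural size of $\int|\curl u|^p$ over it. The iteration replaces each hole by a flow whose holes have at most half its total cost.

The flow around a hole is described by a holomorphic function, whose Laurent coefficients form a symplectic vector space. We show that nested vortex layers can approximate arbitrary Hamiltonian flows on this space. We use them to replace each conjugate pair $(g,f)$, $f>0$, by the spiral $\sqrt{2f/N}\,e^{-iNg}$. The new coefficients are smaller by $N^{-1/2}$ and vary $N$ times faster. They therefore fit into a hole with $U\rho\approx N^{-1/2}$ and $U/\rho\approx N$, whose cost is
\[
\rho^{2-p}U^p\approx N^{p-3/2}.
\]
The layers need a strong ambient circulation. We switch it on and off with rings of fast vortex pairs, which are almost transparent to the rest of the flow.

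\subsection{Obtaining compact support}
All remaining errors are small mismatches between two holomorphic functions on an annulus. Proposition \ref{prop:seam} removes such a mismatch exactly, without changing anything outside the annulus, by inserting holes of small total cost.

\subsection{Sources of the ideas}
The spiral is Nash's \cite{N}; its symplectic use is in the spirit of Gromov \cite{G}. Generating flows by shears follows Anders\'en--Lempert theory \cite{AL}. Runge approximation under quadratic period conditions is familiar from the theory of null curves \cite{AF}. Fast dipoles were brought to this problem in \cite{BCK}, with a different role. The compactly supported background flow in Section \ref{sec:final} uses Crowdy's Schwarz function ansatz \cite{Cr}.

\subsection{Notation}
\begin{enumerate}[(a)]
\item We identify $\R^2$ with $\C$ and set $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\curl u$. Time ranges over $\R$.
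\item For $f$ holomorphic on an annulus about $0$, $f_n$ is the coefficient of $z^n$. Angular means are written $\langle\cdot\rangle$.
\item For a \emph{rate} $W>0$ we use the Banach algebra norm $\|f\|_W=\sum_{j=0}^7\frac{W^{-j}}{j!}\sup|\partial_t^jf|$. We call $f$ \emph{smooth} if all its time derivatives are bounded. Annuli are shrunk slightly when necessary.
\item Every construction is \emph{uniform}: its parameters and estimates depend only on the bounds assumed for the input.
\item Every construction is \emph{causal}: inputs that agree on $(-\infty,t_0]$, $t_0\ge0$, give outputs that agree there. Indeed, the only operations we use that are not local in time are averaging over the past and integration from $0$ to $t$.
\end{enumerate}

\section{Preliminaries}

\subsection{Data and periods}
A \emph{datum} is a function $w(t,z)$, holomorphic on an annulus, with $w_{-1}$ imaginary and constant, together with a constant $\Omega\in\R$. Its \emph{flow} is $u=\bar w+i\Omega z$, which has vorticity $2\Omega$. In a frame with origin $X(t)$ the same flow is described by
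\[
w^X(\zeta)=w(X+\zeta)+\overline{i\Omega X-\dot X}.
\]
The \emph{torque} and the \emph{periods} of $w$ are
\[
T(w)=\pi\Im(w^2)_{-2},\qquad \Pi(w)=\big(w_{-1},\,w_{-2},\,(w^2)_{-1},\,T(w)\big).
\]
We call $w$ \emph{balanced} if $w_{-2}=(w^2)_{-1}=0$, and \emph{centered} if also $w_0=0$. We say that it has \emph{storage} $L(t)$ if $T(w)=\dot L$.

\begin{lemma}[Conservation laws]\label{lem:cons}
Put $\mathcal F(w)=\dot w_{-2}-i\Omega w_{-2}+\frac12\overline{(w^2)_{-1}}$. Suppose that the vorticity in the region $A$ between two circles about $0$ is piecewise constant with material interfaces, apart from point vortices moving with the regular part of the velocity. Then the data on the two circles satisfy
\[
\mathcal F(w^{\rm out})=\mathcal F(w^{\rm in}),\qquad T(w^{\rm out})-T(w^{\rm in})=-\frac12\frac d{dt}\int_A|z|^2\omega .
\]
If $w^X_{-2}=0$, then $w^X$ is balanced if and only if $\mathcal F(w)=0$. In that case $T(w)=T(w^X)-\frac\gamma2\frac d{dt}|X|^2$, where $\gamma=2\pi iw_{-1}$.
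\end{lemma}
\begin{proof}
Test the vorticity equation with $z$ and $|z|^2$. Since $\omega=2i\partial_{\bar z}\bar u$, we have $\int_Az\omega=\oint_{\partial A}z\bar u\,dz$ and $\int_Az^j\bar u\omega=\frac12\oint_{\partial A}z^j\bar u^2dz$. Inserting $\bar u=w-i\Omega\bar z$ gives the first two identities. The others follow by substituting the formula for $w^X$.
\end{proof}

A bounded family of holomorphic functions is \emph{nondegenerate} if $1,z,w,zw$ are linearly independent for each $w$ in its closure under locally uniform convergence. It is \emph{strongly nondegenerate} if $1/z$ can be added to this list. By compactness, a nondegenerate family satisfies, on a smaller annulus and for some $n_0\ge3$ and $\delta>0$,
\begin{equation}\label{jets}
\sum_{j\le n_0}\big|\partial_z^j\big(c\cdot(1,z,w,zw)\big)\big|\ge\delta|c|\qquad\text{for all }c\in\C^4 .
\end{equation}
One can take $n_0=3$ where the Wronskian $3w''^2-2w'w'''$ stays away from zero. This is the case near $z^{-m}$, $m\ge3$.

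\begin{lemma}[Adjusting periods]\label{lem:adjust}
For $w$ near a nondegenerate family and small $y$ there is a Laurent polynomial $e(w,y)$ of bounded degree, smooth in $(w,y)$, with $e(w,0)=0$ and $\Pi(w+e)=\Pi(w)+y$. For a strongly nondegenerate family one can also prescribe a small value of $e_0$.
\end{lemma}
\begin{proof}
The derivative of $(\Pi(w+e),e_0)$ pairs $e$ with $1,z,2w,2zw,1/z$ under $\oint\cdot\,dz$. By independence and compactness it is uniformly onto on Laurent polynomials of some fixed degree. Apply the implicit function theorem with the right inverse of least norm.
\end{proof}

\subsection{Holes}
Fix $\delta_*\in(0,1)$ so small that the functions in the next definition satisfy \eqref{jets} with $n_0=3$, uniformly on $\frac12<|z|<\frac9{10}$.

\begin{dfn}
Let $0<\e\le1$. A \emph{standard $\e$-datum} is a balanced datum with $w_{-1}=0$ and storage $L$ with the following property. For some $m\in\{3,4,5,6\}$, the function $z^mw$ is holomorphic in the unit disc, has a constant value $c$ with $|c|=1$ at $0$, and
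\[
\|z^mw-c\|_\e+\|L\|_\e+|\Omega|\le\delta_* .
\]
Let $\psi$ be the stream function of $\bar w$ with zero angular mean. Let $\chi$ be a fixed radial cutoff, equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. An \emph{$\e$-hole} is a moving disc $B_\rho(X(t))$ in which
\[
u=\dot X+Uv\Big(\frac U\rho t,\frac{z-X}\rho\Big),\qquad v=i\Omega\zeta+\nabla^\perp(\chi\psi).
\]
\end{dfn}

In a hole we have $\partial_t\omega+\dv(u\omega)=\dv G$, where $G$ is supported inside the hole and $\|G\|_{L^1}\le CU^2\rho$. A \emph{perforated flow} is a divergence-free $u\in C_tW^{1,3/2}_{\rm loc}$, with vorticity bounded in $L^{3/2}$, which has countably many disjoint $\e$-holes and satisfies
\begin{equation}\label{perf}
\partial_t\omega+\dv(u\omega)=\sum_j\dv G_j .
\end{equation}
We put $\cost_p=\sum_j\rho_j^{2-p}U_j^p$ and require $\cost:=\cost_{3/2}$ to be finite. To \emph{join} two data is to find a perforated flow on an annulus that equals the flow of the first near the outer boundary and that of the second near the inner boundary. To \emph{fill} a datum is to find a perforated flow on a disc that equals its flow near the boundary.

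\subsection{Seams}

\begin{prop}[Seams]\label{prop:seam}
Given $n_0\ge3$ there is an integer $n$, equal to $6$ if $n_0=3$, with the following property. For each annulus and each $B\ge 1$ there are $c,C>0$ such that, if $w_\pm$ are data with the same $\Omega$, $\|w_+\|_W+|\Omega|\le B$, $w_+$ satisfies \eqref{jets} with $\delta\le1$, and
\[
\Pi(w_+)-\Pi(w_-)=(0,0,0,\dot\ell),\qquad \|w_+-w_-\|_W+\|\ell\|_W\le\eta\le c\min\{\delta^C,(\e/W)^n\},
\]
then $w_+$ can be joined to $w_-$ with $\cost+\sup_t\|\omega-2\Omega\|_{L^{3/2}}^{3/2}\le\eta^{1/(5n)}$.
\end{prop}

We call such a join a \emph{seam}. Note that the smallness required of $\eta$ is independent of $\e$ if $W/\e$ is fixed. We prove the proposition together with the following lemma.

\begin{lemma}[Multipoles]\label{lem:multi}
There is an unbounded set $\cN$ of integers such that for each $m\in\cN$ there are $\delta_m,C_m>0$, independent of $\e$, with the following property. Every balanced datum on $\frac12<|z|<1$ with $w_{-1}=0$, storage $L$ and $\|w-z^{-m}\|_\e+\|L\|_\e+|\Omega|\le\delta_m$ can be filled with $\cost+\sup_t\|\omega\|_{L^{3/2}}\le C_m$.
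\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:seam} and Lemma \ref{lem:multi}]
We may take the annulus to be $|\log|z||<h$. Let $n\ge n_0+3$, $M=\lceil\eta^{-1/(10n)}\rceil$ and $z_j=e^{2\pi ij/M}$. All estimates are in $\|\cdot\|_W$, and $\lesssim$ allows a factor $C(h\delta)^{-C}$.

\emph{Step 1: a ring of poles.} Put $g=w_+-w_-$, $w^0=w_-+\sum_{k\ge0}g_kz^k$, $F=(1,z,w^0,zw^0)$ and $\mathsf D=\diag(1,1,2,2)$. Let $\Lambda(f)=\frac1{2\pi i}\oint_{|z|=1}gf\,dz$, and let $\Lambda_j$ be the contribution of the arc from $z_j$ to $z_{j+1}$. With $\tau=(w_+^2-w_-^2)_{-2}$, the hypothesis gives
\[
\|\mathsf D\Lambda(F)-(0,0,0,\tau)\|_W\lesssim\eta^2,\qquad \pi\Im\tau=\dot\ell .
\]
We identify a principal part $s$ at $z_j$ with the functional $s[f]=\Res_{z_j}(sf)$. By \eqref{jets}, the map $s\mapsto s[F]$ has a right inverse $R_j\lesssim1$ with values in principal parts of order at most $n_0+1$. Set $c_j=\sum_{i<j}\Lambda_i(F)$ and
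\[
\Lambda_j'=\Lambda_j+R_jc_j-R_{j+1}c_{j+1},\qquad 0\le j<M .
\]
Then $\Lambda_j'(F)=0$ and $\sum_j\Lambda_j'=\Lambda-R_0\Lambda(F)$. Define $s_j[f]$ by applying $\Lambda_j'$ to the Taylor polynomial of $f$ at $z_j$ of degree $n-2$. If $f$ is holomorphic and bounded by $1$ within distance $h/20$ of $z_j$, then
\[
|s_j[f]-\Lambda_j'(f)|\lesssim\eta M^{n_0+1-n}\le\eta M^{-2}.
\]
Finally add $R_0\Lambda(F)$ to $s_0$. The coefficients of all $s_j$ are $\lesssim\eta$. Taking $f=1/(z-\cdot)$ shows that $w^0+\sum_js_j$ is within $\lesssim\eta/M$ of $w_\pm$ on $\frac h4<\pm\log|z|<\frac{7h}8$.

\emph{Step 2: exact balance.} Put $\beta=\eta M^{-2}$ and, with unknowns $y_j,y\in\C^4$,
\[
w=w^0+\sum_j\big(s_j+\beta(z-z_j)^{-n}+R_jy_j\big)+z^{-1}\,y\cdot\overline{F(1/\bar z)} .
\]
We require that $\Res_{z_j}(w,zw,w^2,zw^2)$ be $(0,0,0,\tau)$ for $j=0$ and zero otherwise. We also require that these four functions have the same integrals over $\log|z|=-h/2$ as the corresponding functions for $w_-$.

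At $y_j=y=0$ the errors in these two sets of equations are $\lesssim\eta M^{-2}$ and $\lesssim\eta/M$. Their principal linear part is triangular. Its diagonal blocks are $\mathsf D$ and $\mathsf D$ times the Gram matrix of $F$ on the unit circle. The latter has inverse $\lesssim1$, by \eqref{jets}, Cauchy's estimates and interpolation. So the whole linear part has inverse $\lesssim M$. The remaining terms have Lipschitz constant $\lesssim\eta M^{2n+1}$ on the ball of radius $\eta$. The contraction principle gives a solution with $y_j\lesssim\eta M^{-2}$ and $y\lesssim\eta/M$. By the residue theorem, the periods of $w$ outside the ring equal those of $w_+$.

Let $U=M$ and $\rho=(\beta/U)^{1/n}\le\eta^{1/n}$. On $B_\rho(z_j)$, in the units $(\rho,U)$, the function $\zeta^nw^{z_j}$ differs from $1$ by $\lesssim M^2\rho+M^{-1}$. The storage is at most $\eta/(U\rho^3)\le(\eta M)^{1/2}$, the rescaled $\Omega$ is $\Omega\rho/U$, and $W\le\e U/\rho$. Thus for $n=6$ these discs can be made $\e$-holes. Their total cost is $M\rho^{1/2}U^{3/2}\le C\eta^{1/(4n)}$.

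\emph{Step 3: iteration, for $n_0=3$ and $n=6$.} It remains to join $w_+$ to $w$ and $w$ to $w_-$ on the annuli $\frac h2<\pm\log|z|<\frac{3h}4$. These are two problems of the same kind, with $\ell=0$, half-width $h/8$ and mismatch at most $\eta^{1+1/(20n)}$. At level $k$ we have $2^k$ problems with $h_k=8^{-k}h$ and $\eta_k=\eta^{(1+1/(20n))^k}$. If $\eta\le c\delta^C$, every factor $C(h_k\delta)^{-C}$ is bounded by an arbitrarily small power of $1/\eta_k$, and \eqref{jets} persists with $\delta/2$.

On the annuli not yet treated, interpolate the two stream functions by a cutoff. The resulting errors in $\omega$ and in \eqref{perf} tend to zero. Hence the flows converge in $C_tW^{1,3/2}$ to the required join, and $\sum_k2^k\eta_k^{1/(4n)}$ gives the stated bound.

\emph{Step 4: the lemma.} For an integer $K\ge3$ consider
\[
w^*(z)=\sum_{\xi^K=1}\xi\, s(\xi z),\qquad s(z)=\sum_{j=3}^6d_j(z-1)^{-j}.
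\]
The residues of $(w^*)^2$ and $z(w^*)^2$ at $1$ are two quadratic forms in $d\in\C^4$, so they have a common zero $d\neq0$. By symmetry, all periods then vanish at every pole. A sufficiently small disc around each pole carries a standard $\e$-datum, for every $\e$.

At infinity, $w^*$ contains only powers $z^{-1-lK}$ with $l\ge1$. Let $z^{-m}$ be the first that occurs, normalize its coefficient to $1$, and put $m$ in $\cN$. As $r\to0$, $r^{-m}w^*(z/r)\to z^{-m}$ on $\frac12<|z|<1$. Fix $r$ small and join the given datum to this function by Step 3. This proves the lemma.

For general $n_0$, choose $n\in\cN$ with $n\ge n_0+3$ and fill the discs of Step 2 by the lemma. This multiplies the estimates by a constant, and Step 3 applies unchanged.
\end{proof}

\subsection{Regularity of the energy}
The next lemma is the usual commutator argument; compare \cite{CET,CCFS,I}.

\begin{lemma}\label{lem:energy}
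Let $u\in C_tL^2$ solve \eqref{euler} with $\curl u\in C_tL^p$, $1<p\le\frac32$. Then $E=\int|u|^2$ is $C^{0,2p-2}$, with a bound depending only on these norms. If $p=\frac32$, then $E$ is constant.
\end{lemma}
\begin{proof}
Let $E_r$ be the energy of the mollification $u_r$. We have $\|u(\cdot+h)-u\|_2\le C|h|^{2-2/p}$ and $\|\nabla u_r\|_\infty\le Cr^{-2/p}$. Hence $|E-E_r|\le Cr^{4-4/p}$ and $|\dot E_r|\le Cr^{4-6/p}$. Choose $r^{2/p}=|t-s|$. On compact time intervals $\|\nabla u_r\|_\infty=o(r^{-2/p})$, which gives the last claim.
\end{proof}

\section{Main Proposition}

\begin{prop}[Main Proposition]\label{prop:main}
For $1<p<\frac32$ there is $\e_p>0$ with the following property. If $\e\le\e_p$, every standard $\e$-datum can be filled, using $\e$-holes, with
\[
\cost_p\le2^{-p},\qquad \cost+\sup_t\|\omega\|_{L^{3/2}}\le C(p,\e).
\]
\end{prop}

The proof occupies Sections \ref{sec:blocks}--\ref{sec:mainproof}. We first record its consequence.

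\begin{cor}[Closing the holes]\label{cor:close}
If $\e\le\e_{4/3}$, every standard $\e$-datum can be filled by an exact solution of the vorticity equation whose vorticity is continuous and uniformly bounded in $L^p$ for each $p<\frac32$.
\end{cor}
\begin{proof}
The holes of a filling of the unit disc satisfy $\sum\rho_j^2\le1$. By H\"older's inequality, $\cost_p\le2^{-p}$ therefore implies $\cost_{p'}\le\frac12$ for $1\le p'\le p$. Also, shrinking an $\e$-hole of order $m$ about its pole by a factor $s$, and replacing $U$ by $s^{-m}U$, produces an $s^{m+1}\e$-hole. So we can decrease $\e$ at the price of a constant factor.

Take $\frac43=p_1<p_2<\dots\to\frac32$. In phase $i$, apply Proposition \ref{prop:main} with exponent $p_i$ repeatedly to all holes. Each step halves $\cost_{p_l}$ for $l\le i$ and keeps $\cost$ finite. By scaling, successive vorticities satisfy $\|\omega_{k+1}-\omega_k\|_{p_l}^{p_l}\le C_i\cost_{p_l}(u_k)$ for every $l$. Pass to phase $i+1$ once $C'_{i+1}\cost_{p_l}\le2^{-i}$ for all $l\le i$, where $C'_{i+1}$ accounts for $C_{i+1}$ and for decreasing $\e$.

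Then $u_k$ converges in $C_tW^{1,p}$ for every $p<\frac32$, and $u_k\omega_k$ converges in $C_tL^1$. The defect in \eqref{perf} disappears, since $\sum U_j^2\rho_j\le\cost_{4/3}^{3/2}\to0$.
\end{proof}

\section{The Building Blocks}\label{sec:blocks}

\subsection{Vortex cores}

\begin{lemma}\label{lem:core}
Let $w=\frac\gamma{2\pi iz}+f$, where $\gamma\ne0$, $f$ is smooth and holomorphic near $0$, $f(t,0)=0$ and $|f'(t,0)|\ge c>0$. For each $\e$, the datum $w$ can be filled at arbitrarily small cost.
\end{lemma}
\begin{proof}
Normalize $\gamma=2\pi$. Replace the point vortex by a patch $|z|<\rho(1+h(t,\theta))$ with area $\pi\rho^2$, centroid $0$ and additional vorticity $2\rho^{-2}$. In the variable $\zeta=z/\rho$, let $\Psi$ be the total stream function plus an auxiliary term $\Re(\lambda(t)\zeta)$. The boundary is material if
\[
\rho^2(1+h)\partial_th+\partial_\theta\big[\Psi((1+h)e^{i\theta})\big]=0 .
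\]
At $\rho=0$, $h=0$ the linearization multiplies the $k$th Fourier mode of $h$ by $ik(1-1/|k|)$. The area and the centroid determine the modes $0,\pm1$ of $h$, and $\lambda$ solves the modes $\pm1$ of the equation. The mean of the equation vanishes because the area is constant. So there is a formal power series solution in $\rho$ whose coefficients are smooth in $t$ and trigonometric polynomials in $\theta$. It has $h=O(\rho^2)$ and $\lambda=O(\rho^3)$.

Truncate at order $K$, restore the area and centroid by a dilation and a translation, and let $w^K$ be the exterior datum. With $c_1=f'(t,0)$,
\[
\rho w^K(\rho\zeta)=\frac1{i\zeta}+\rho^2(c_1\zeta+c_2\zeta^{-3})+O(\rho^3),\qquad|c_2|=|c_1| .
\]
Its Wronskian is $-12i\rho^2(c_1\zeta^{-4}-c_2\zeta^{-8})+O(\rho^3)$. Hence \eqref{jets} holds on $2<|\zeta|<3$ with $n_0=3$ and $\delta\ge c\rho^2$.

The residual is the $\theta$-derivative of a function that is $O(\rho^K)$ on any fixed complex strip. Subtract its harmonic extension to the patch from $\Psi$. By Schwarz reflection this extension continues to $|\zeta|<4$ with the same bound. We obtain an exact solution there. By Lemma \ref{lem:cons}, its exterior datum $w^{\rm ex}$ is balanced with storage $O(\rho^2)$.

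On a fixed small annulus $w$ is nondegenerate and $w^K\to w$. Lemma \ref{lem:adjust} gives a Laurent polynomial $e=O(\rho^{K-C})$ of fixed degree with $\Pi(w^K+e)=\Pi(w^{\rm ex})$. Join $w$ to $w^K+e$ on that annulus at cost $o(1)$. Join $w^K+e$ to $w^{\rm ex}$ on $2\rho<|z|<3\rho$ at cost $O(\rho^{-1}\rho^{(K-C)/30})$. Here $C$ is independent of $K$. Fix $K$ large and let $\rho\to0$.
\end{proof}

\subsection{Transparent rings}

\begin{lemma}\label{lem:ring}
Let $w$ be a smooth, centered, strongly nondegenerate datum and let $\Gamma\in\R$. For each $\e$, the datum $w$ can be joined to $w^-=w+\frac\Gamma{2\pi iz}$ at arbitrarily small cost.
\end{lemma}
\begin{proof}
The datum $w^-$ is also centered and strongly nondegenerate, and has the same torque. By truncation, Lemma \ref{lem:adjust} and a seam on each side, we may assume that $w$ is a Laurent polynomial. By scaling and reflection we may assume that the annulus contains the unit circle and that $\Gamma<0$.

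\emph{Step 1: the ansatz.} Let $\Lambda\to\infty$, $M=\lceil B\log\Lambda\rceil$, $q=-\Gamma/M$ and $\kappa=(q/2\pi\Lambda)^{1/2}$. We use $M$ pairs of point vortices, with circulations $q+q/\kappa$ and $-q/\kappa$, located at
\[
z_1=X+Y,\qquad z_2=X+(1+\kappa)Y .
\]
Here $X,Y$ are functions of $(t,\varphi)$, evaluated at $\varphi=\varphi(t)+2\pi j/M$, where $\dot\varphi=\Lambda(1+\nu(t))$ and $\varphi(0)=0$. The ambient datum is $w^-+e$, with $e(t)$ a Laurent polynomial of fixed degree. Let $f$ be the velocity due to the ambient flow and the other pairs. Put $\mathcal B=(f(z_2)-f(z_1))/\kappa$, $\mathcal A=f(z_1)-\mathcal B$ and $Y=e^{i\varphi+y}$. The point vortex equations are the case $\mu=0$ of
\begin{align*}
(1+\nu)\partial_\varphi X&=\Lambda^{-1}(\mathcal A-\partial_tX),\\
(1+\nu)(i+\partial_\varphi y)-ie^{-2\Re y}+\mu&=\Lambda^{-1}(\mathcal B/Y-\partial_ty),
\end{align*}
where $\mu(t)$ is a real auxiliary unknown. We impose $\langle X\rangle=\langle\Im y\rangle=\langle\mathcal A\rangle=0$ and
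\[
\mathcal J:=\langle\Im(\bar X\partial_\varphi X)\rangle-(1+\kappa)\langle\Im(\bar Y\partial_\varphi Y)\rangle=-(1+\kappa).
\]
We also require the $\varphi$-average of the total datum inside the ring to have periods $\Pi(w^-)$.

\emph{Step 2: formal solution.} Expand in $\Lambda^{-1}$, treating $M$ and $\kappa\le M^{-2}$ as parameters. At order zero all unknowns vanish. The conditions hold there because $w_0=0$ and because a uniform circle of vortices induces no velocity inside.

At order $j$, the first equation determines $X_j$. The real part of the second, together with $\mathcal J$, determines $\Re y_j$ and $\mu_j$. Its imaginary part determines $\Im y_j$ and $\nu_j$. Finally $e_j$ is chosen to satisfy the conditions on $\langle\mathcal A\rangle$ and on the periods, whose linearization is the surjective map of Lemma \ref{lem:adjust}.

Distinct pairs are at distance at least $c/M$, and divided differences in $\kappa$ are averages of derivatives. By induction, the coefficients of order $j$ are therefore trigonometric polynomials of degree bounded independently of $M$ and $\kappa$. They and their time derivatives are bounded by powers of $M$.

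Up to a constant factor, $\mathcal J$ is the Poincar\'e invariant $\sum\gamma_i\oint\Im(\bar z_i\,dz_i)$ of a loop of point vortex configurations. The Hamiltonian part of the motion preserves it, so
\[
0=\dot{\mathcal J}=2(1+\kappa)\Lambda\mu\langle\Im(\bar Y\partial_\varphi Y)\rangle .
\]
Hence $\mu=0$ as a formal series. Truncating $X,Y,\nu,e$ at a sufficiently high order leaves errors $O(\Lambda^{-K})$, for any given $K$.

\emph{Step 3: exact solution.} We now measure errors at the rate $\Lambda^2$. The periods inside the ring involve only finitely many Taylor coefficients of the field of the pairs. Up to $O(\Lambda^{-K})$, these are sums over $M$ equidistant phases of trigonometric polynomials of degree less than $M$. So the actual inner periods are $\Pi(w^-)+O(\Lambda^{-K})$.

Correct the velocities of the $2M$ vortices exactly by adding a Lagrange interpolation polynomial to the ambient datum. The product of the distances from one vortex to the others is at least $\kappa C^{-M}$, so this polynomial is $O(\Lambda^{-K+CB})$. Then correct the inner periods exactly by adding $\prod_i(1-z/z_i)$ times a Laurent polynomial of fixed degree, the product being over all vortices. This does not affect the vortices. It is possible as in Lemma \ref{lem:adjust}, because the product tends to $1$ on inner circles. For $K$ large in terms of $B$, both corrections are $O(\Lambda^{-B})$.

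We now have an exact point vortex flow. Its vortices satisfy $\sum\gamma_iz_i=Mq\langle X\rangle=0$ and
\[
\sum\gamma_i|z_i|^2=Mq\big\langle|X|^2-(1+\kappa)|Y|^2\big\rangle .
\]
By Lemma \ref{lem:cons} its outer periods are $\Pi(w)+(0,0,0,\dot\ell)$, where $\ell\to0$ with all derivatives.

\emph{Step 4: seams.} On fixed annuli outside and inside the ring, the $\varphi$-averaged data of Step 2 tend to $w$ and $w^-$ with all time derivatives. Adjust their periods to those of the exact flow, and join them to $w$ and $w^-$ at cost $o(1)$.

The field of a pair on these annuli is bounded and analytic in a fixed strip in $\varphi$. So the adjusted averages differ from the exact data by $O(e^{-cM})=O(\Lambda^{-cB})$ at the rate $\Lambda^2$, with $c$ independent of $B$ and $K$. For $B$ large, Proposition \ref{prop:seam} joins them at cost $o(1)$.

Finally fix $\Lambda$ and apply Lemma \ref{lem:core} in the frame of each vortex. The required lower bound on the strain is supplied by its partner.
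\end{proof}

\subsection{Lenses}
On the circle $|z|=e^{-s}$ write
\[
zw(z)=w_{-1}+ib(\theta)-\partial_\theta a(\theta),
\]
with $a,b$ real and of mean zero. Thus $a$ is the nonradial part of the stream function and $b=\partial_sa$. Let $\cP$ be the space of Fourier coefficients $(a_k,b_k)_{k\ge2}$ that decay faster than every exponential. Let $\cP_n$ be the subspace with modes $2\le k\le n$, with the symplectic form $\Re\sum d\bar a_k\wedge db_k$. Rotations act on the mode $k$ with weight $k$, and reflection acts by conjugation. The torque $T=-2\pi\langle b\,\partial_\theta a\rangle$ is a constant multiple of the Hamiltonian of the rotations.

We also keep track of a radial velocity profile $V(s)$, and consider three moves.
\begin{enumerate}[(a)]
\item A \emph{drift} $D_\ell$ of length $\ell>0$ solves $a_k'=b_k$, $b_k'=k^2a_k$, $V''=V$ over an interval of length $\ell$.
\item A \emph{shear} $E(\sigma)$, allowed when $V\ne0$, adds $\sigma a$ to $b$ and $\sigma V$ to $V'$.
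\item A \emph{quadratic shear}, allowed when $V=0$, adds $c(a^2-\langle a^2\rangle)$ to $b$, where $c\in\R$.
\end{enumerate}
A \emph{lens} is a finite sequence of moves that starts with $V=V'=1$ and ends with $V=V'$, and in which every shear of either kind is preceded and followed by a drift. If the mode $k=1$ vanishes initially, it remains a complex multiple of $(V,V')$. So $a_1=0$ at every quadratic shear, and the lens defines a continuous polynomial map $\Phi:\cP\to\cP$. The size of $V$ plays no role, so lenses can be composed.

\begin{lemma}[Realization]\label{lem:real}
Fix a lens. Let $x$ range over a bounded subset of some $\cP_n$, viewed as Laurent polynomials, and let $|\Omega|\le1$. For large $\Gamma$, the flow of $x+\Gamma/(iz)$ continues inward from the unit circle as a steady Euler flow with the following properties.
\begin{enumerate}[(i)]
\item The vorticity is piecewise constant. It jumps across finitely many nested analytic streamlines, which contain no stagnation points and are separated by circles. The jumps $\kappa_j$ and the areas of the enclosed domains $\mathcal D_j$ do not depend on $(x,\Omega)$.
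\item Inside the last streamline the vorticity is $2\Omega$ and the datum is
\[
\Gamma'/(iz)+O(1)z^{-2}+\Phi(x)+o(1),\qquad|\Gamma'|\asymp\Gamma .
\]
Here $\Phi(x)$ is read on the circle where the lens ends.
\item $\sum_j\kappa_j\int_{\mathcal D_j}|z|^2$ is constant up to $o(1)$.
\end{enumerate}
The estimates hold as $\Gamma\to\infty$ on any fixed annulus, with all derivatives in $(x,\Omega)$.
\end{lemma}
\begin{proof}
Let a closed streamline have Schwarz function $S$, so that $\bar z=S(z)$ on it. Replacing $(w,\Omega)$ inside it by
\begin{equation}\label{cross}
\big(w+\tfrac i2\kappa S,\ \Omega+\tfrac12\kappa\big)
\end{equation}
keeps the velocity continuous and gives a steady solution. For a curve $r=R+h(\theta)$ enclosing area $\pi R^2$ we have $S=(R+h)^2/z$, where $\theta$ is determined by $z=(R+h(\theta))e^{i\theta}$. To leading order, \eqref{cross} therefore adds $\kappa Rh$ to $b$. All curves below are found by the implicit function theorem in a space of functions analytic on a wide strip. The estimates also hold for complex parameters, which gives the derivative bounds.

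The radial part of the flow has azimuthal velocity $\Gamma(V+o(1))$ and vorticity $\Gamma((V-V')/r+o(1))$. For a shear at radius $R$, take $\kappa=-\Gamma\sigma V/R$. The streamline is given by $h=-a/(\Gamma V)+o(1/\Gamma)$, so $b$ increases by $\sigma a+o(1)$.

For a quadratic shear, let $R$ be the nearby zero of the radial profile constructed so far, computed with $\Omega=0$. Let $\Gamma v$ be the slope there; $v$ tends to a nonzero limit. Put $y=\Gamma^{-3/7}$ and $Q=\Gamma y^2=\Gamma^{1/7}$. Use two streamlines, with area radii $R+jy$ for $j=2,1$, and jumps $\kappa_j=k_jQ^2/y$, where $(k_1,k_2)=(k,-2k)$. The first jump changes the radial profile at the second curve by a relative amount $O(Qy)$, and the nonradial stream function there by $O(Qy)$. With $a$ the incoming trace on $r=R$, both curves therefore satisfy
\[
\Gamma v\big(jyh_j+\tfrac12h_j^2\big)+a=\text{const}+O(Qy).
\]
Solving under the area constraint gives
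\[
\kappa_jh_j=-\frac{k_jQ}{jv}\,a-\frac{k_j}{2j^3v^2}\big(a^2-\langle a^2\rangle\big)+O(Q^{-1}+Q^2y).
\]
The error is $O(\Gamma^{-1/7})$, and the linear terms cancel in the sum. Replacing the two curves by $r=R$ in \eqref{cross} costs $O(Qy)$. Thus $b$ increases by $-\frac{3kR}{8v^2}(a^2-\langle a^2\rangle)+o(1)$, and $k$ is at our disposal.

Change the last jump by a relative amount $o(1)$ so that the final vorticity is exactly $2\Omega$. Finally, at fixed area, $\kappa_j\int_{\mathcal D_j}|z|^2$ varies by $O(|\kappa_j|\|h_j\|^2)=o(1)$.
\end{proof}

Call a map from an open subset of $\cP_n$ to $\cP$ \emph{attainable} if, on compact sets, it is a $C^\infty$ limit of maps of lenses whose total length tends to zero. Limits of attainable maps are attainable. So are compositions: approximate the later factor first and use the continuity of its lens map.

\begin{lemma}\label{lem:attain}
The following maps are attainable on $\cP_n$:
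\begin{enumerate}[(i)]
\item every linear map acting on each $(a_k,b_k)$ by a matrix in $SL_2(\R)$;
\item the flow of every smooth $O(2)$-invariant Hamiltonian, along trajectories in $\{a_n\neq0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Regard $(V,V')$ as the mode $k=1$. Let $\mathsf G\subset SL_2(\R)^n$ be the closed semigroup of limits of products of drifts and shears with total length tending to zero. With $\sigma=(\lambda-1)/\ell$,
\[
E(-\sigma/\lambda)D_\ell E(\sigma)\longrightarrow\diag(\lambda,1/\lambda)\qquad(\ell\to0).
\]
Conjugating $D_\ell$ by these matrices gives, in the limit, $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\tk^2&1\end{smallmatrix}\right)$ for $t>0$.

The first family, the shears and Trotter's formula give all rotations. Hence $\mathsf G$ contains all matrices independent of $k$. The second family and its conjugates then give the rotations by the angles $tk^2$, $t>0$, and by periodicity also those with $t<0$. The generators of one-parameter groups in $\mathsf G$ form a Lie algebra. It contains $\mathfrak{sl}_2$ and $k^2\mathfrak{sl}_2$, hence all $k^{2j}\mathfrak{sl}_2$, hence everything by Vandermonde's determinant. So $\mathsf G=SL_2(\R)^n$.

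Take the identity in the mode $k=1$. Inserting short drifts ensures $V\ne0$ at all shears, and a last small shear restores $V=V'$. This proves (i).

(ii) By the control of the mode $k=1$ we can bring $V$ to zero, apply a quadratic shear, and return to $V=V'$. The new modes $k>n$ have $a_k=0$, so a diagonal map makes them arbitrarily small. Thus the flow of $\langle a^3\rangle$ on $\cP_n$ is attainable, for every $n$. By the product and commutator formulas for flows, so is the flow of each element of the Lie algebra $\mathfrak g$ generated by its conjugates under (i). Diagonal scalings separate the terms $\Re(a_ka_l\bar a_{k+l})$. Hence $\mathfrak g$ contains these terms, also with any $a$ replaced by $b$.

Let $f=x_1\cdots x_J$ be a monomial of weight zero in the coordinates of $\cP_n$ and their conjugates. Put the factors of positive weight first. Let $m_j$ be $n$ plus the weight of $x_1\cdots x_j$, so that $m_j>n$ for $0<j<J$. In a larger $\cP_{n'}$, take successive Poisson brackets of
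\[
\Re(a_nx_1\bar a_{m_1}),\quad\Re(x_2b_{m_1}\bar a_{m_2}),\quad\dots,\quad\Re(x_Jb_{m_{J-1}}\bar a_n).
\]
After using $j<J$ of them, the result is odd in the modes above $n$, and its part linear in those modes is $\pm\Re(a_nx_1\cdots x_j\bar a_{m_j})$. The final result is $\pm|a_n|^2\Re f$ plus terms at least quadratic in those modes. Its flow preserves $\cP_n$ and restricts there to the flow of $\pm|a_n|^2\Re f$.

The case $f=1$ is covered by (i). The functions $\Re f$ span the invariant polynomials. It remains to approximate $H/|a_n|^2$ by invariant polynomials, where $H$ is the given Hamiltonian.
\end{proof}

\section{The perturbations}

We now assemble the building blocks.

\begin{prop}\label{prop:centered}
Fix $1<p<\frac32$, $\eta>0$, a strongly nondegenerate family and constants $C_j$. For all sufficiently small $\e$, every centered datum with values in this family and with
\[
T(w)=0,\qquad|\Omega|\le1,\qquad|\partial_t^jw|\le C_j\e^j\quad(j\ge0)
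\]
can be filled with $\cost_p\le\eta$ and with $\cost+\sup_t\|\omega\|_{L^{3/2}}\le C(\e)$.
\end{prop}

\begin{proof}
We may assume that the annulus lies just outside the unit circle. The parameters are fixed in the following order:
\begin{center}
\begin{tabular}{l|l}
Parameter & Role\\\hline
$D,m,\sigma$ & truncation and auxiliary modes\\
$c,N$ & amplitude and frequency of the twist\\
lens, $\Gamma$ & steady realization\\
$v$ & generic perturbations of the interfaces\\
$\e$ & speed of the motion
\end{tabular}
\end{center}
The two rings are inserted last. By H\"older's inequality, holes of small $\cost$ in a bounded region have small $\cost_p$.

\emph{Step 1: finitely many modes.} Truncate $w$ to the modes $k\le D$ and restore $\Pi$ and $w_0=0$ by Lemma \ref{lem:adjust}. Call the result $x(t)$, and include $\Omega$ among its coordinates. By strong nondegeneracy, $x(t)$ stays in a compact subset $\mathcal X$ of the finite-dimensional manifold of centered, torque-free Laurent polynomials. Moreover $|\partial_t^jx|\le C_j'\e^j$.

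Let $J=2(D-1)$ and $k_j=D+2j$ for $1\le j\le J$. Take $m\in\cN$ with $m>k_J+2$, and put $n=m+3$. For $|\lambda|\le1$ consider
\begin{equation}\label{input}
x+\sigma\big(\bar\lambda z^{-m-1}+z^{-n}+z^{-n-1}\big).
\end{equation}
This datum is centered and has the periods of $x$. We will take $\lambda=\lambda(x)$ with $C^7$ norm at most $1$. For $D$ large and $\sigma$ small, a seam of rate $\e$ joins $w$ to \eqref{input} at small cost, independently of $\e$.

\emph{Step 2: the twist.} We apply attainable maps to the nonradial part of \eqref{input}. First a linear map makes $a_{n-1}=a_n=i$ and $b_{n-1}=b_n=0$.

Now \emph{any} Hamiltonian $H$ on $\cP_{n-2}$ can be used. Indeed, put $\phi=\arg(a_n\bar a_{n-1})$ and replace the arguments of $H$ by $e^{-ik\phi}(a_k,b_k)$. The result is rotation invariant on the set $\{a_{n-1}\ne0,\ \Im(a_ne^{-in\phi})>0\}$. This set is disjoint from its mirror image, so the function extends to an $O(2)$-invariant one. Its flow fixes $a_{n-1},a_n$ and acts on $\cP_{n-2}$ as the flow of $H$. It changes $(b_{n-1},b_n)$ by a multiple of the constant vector $\nabla\phi$. By conservation of torque, this multiple vanishes whenever the torque in $\cP_{n-2}$ returns to its initial value $0$.

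Let $(g_j,f_j)_{j\le J}$ be the real conjugate coordinates of the modes $2,\dots,D$, and let $(\xi_j,\upsilon_j)=(\Re a_{k_j},\Re b_{k_j})$, which vanish initially. Translate each $f_j$ by a constant so that $f_j\ge1$ near $\mathcal X$. Then apply the time-one flows of
\[
\sum_j\upsilon_j\sqrt{2f_j/N}\qquad\text{and}\qquad\frac N2\sum_jg_j(\xi_j^2+\upsilon_j^2).
\]
The first sets $\xi_j=\sqrt{2f_j/N}$ and changes nothing else. The second reduces the momenta $f_j$ to zero and gives
\[
\xi_j+i\upsilon_j=\sqrt{2f_j(x)/N}\;e^{-iNg_j(x)},
\]
where $f_j(x)$ denotes the translated initial value. Also translate $a_{m-1}$ by $i$.

The torque in $\cP_{n-2}$ is now zero. Hence $b_k=0$ for $k\le D$ and for $k=n-1,n$, and diagonal maps make all these modes arbitrarily small. Further linear maps normalize the modes $m-1,m$ and compensate in advance for a final drift to the radius $\rho$, where
\[
\rho=N^{-3/4},\qquad U=c^{-1}N^{1/4}.
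\]
We obtain a lens whose output, in the variable $\zeta=z/\rho$, is arbitrarily close in $C^8(x,\lambda)$ to
\begin{equation}\label{output}
U\big(\zeta^{-m}+\lambda\zeta^{m-1}+c\,\Theta_N(x,\zeta)\big).
\end{equation}
Here $\Theta_N$ has only the modes $k_j$, with coefficients $\sqrt{2f_j}(\cos Ng_j,-\sin Ng_j)$. Its derivatives of order $l$ in $x$ are $O(N^l)$. Fix $c\le1$, independently of $N$ and $\e$, so that
\begin{equation}\label{small}
\|c\,\Theta_N(x(t),\cdot)\|_{N\e}\le\delta_m/2\qquad\text{on }\tfrac12<|\zeta|<4,
\end{equation}
and so that $\zeta^{-m}+c\Theta_N$ is strongly nondegenerate. Then fix $N$ so large that $\rho/U<\delta_m/8$ and
\begin{equation}\label{gain}
\rho^{2-p}U^p=c^{-p}N^{p-3/2}
\end{equation}
is much smaller than $\eta/C_m$.

Realize the lens by Lemma \ref{lem:real}, and recenter its innermost datum at $X=w_{-2}/w_{-1}=O(1/\Gamma)$. By Lemma \ref{lem:cons} the recentered datum is balanced, that is,
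\[
w^X_{-1}w^X_0+\sum_{k\ge2}w^X_kw^X_{-k-1}=0 .
\]
The sum couples only adjacent modes, so by \eqref{output} it equals $U^2(\lambda+o(1))$. The implicit function theorem gives $\lambda(x)$, small in $C^7$, for which the sum vanishes. For this choice the recentered datum is centered. By Lemma \ref{lem:real}(iii), we can fix $\Gamma$ so large that the variations of $\sum\kappa_j\int_{\mathcal D_j}|z|^2$ and of $\Gamma'|X|^2$ are much smaller than $\delta_mU\rho^3$ in $C^7(x)$.

\emph{Step 3: generic interfaces.} Call an interface \emph{good} if the six real functions
\begin{equation}\label{six}
1,\quad\Re z,\quad\Im z,\quad\Re w,\quad\Im w,\quad\Re(zw)
\end{equation}
are linearly independent on it for every $x\in\mathcal X$. By \eqref{cross} this does not depend on the side from which $w$ is taken. It implies that both adjacent data are nondegenerate. To see this, normalize a complex relation among $1,z,w,zw$ so that the coefficient of $zw$ is real, and take its real part.

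We claim that an interface becomes good after an arbitrarily small perturbation of its outer datum that preserves $\Pi$. Add a Laurent polynomial $v$, restore the periods by Lemma \ref{lem:adjust}, and take the nearby streamline of the same area. For $d\in S^5$ let $G(x,d,v)$ be the corresponding combination of \eqref{six}, as a function on that curve.

Suppose that $G(x,d,0)=0$. We can write $G=\beta\cdot u+(\text{affine function})$ with $\beta(z)=d'+d''z$. Here $\beta\not\equiv0$, since the curve is not a line. If $\psi$ is the stream function of $\bar v$, then, up to finite rank, $D_vG$ is $\beta\cdot\nabla^\perp\psi$ plus a function times $\psi$. By Runge's theorem, the Cauchy data of such $\psi$ are dense up to finite codimension. So $D_vG$ has infinite rank.

By compactness there is a finite-dimensional space of $v$ such that, near each zero of $G$, some projection of $G$ to a space of dimension greater than that of $(x,d)$ is a submersion. By Sard's theorem, $G(\cdot,\cdot,v)$ has no zero for almost every small $v$. This proves the claim.

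Treat the interfaces in turn, from the outside inward. At each one, the outer datum is already nondegenerate. We can therefore take the perturbation so small that a seam of rate $\e$ across it has negligible cost, and that the innermost datum changes as little as we wish.

\emph{Step 4: slow motion.} Now substitute $x=x(t)$. The interfaces move with normal speed $O(\e)$, and this speed has zero integral because the areas are constant. We again proceed inward. Suppose that the actual datum $\tilde w$ outside an interface is within $O(\e)$, in $\|\cdot\|_\e$, of its steady value. Let $\hat w$ be the perturbed steady datum from Step 3.

Add to $\hat w$ the holomorphic function $\hat v$ defined by $\hat v\,dz=f(\theta)\,d\theta$ along the interface. Choose $\Im f$ so that the interface is exactly material, and take $\Re f$ in the span of \eqref{six}. The derivative of the six real periods with respect to $\Re f$ is the pairing with the functions \eqref{six}. It is thus invertible on their span, and we can arrange $\Pi(\hat w+\hat v)=\Pi(\tilde w)$ with $\|\hat v\|_\e=O(\e)$. All these functions are analytic on the wide strips of Lemma \ref{lem:real}, so $\hat v$ is defined on the annuli we need. Join $\tilde w$ to $\hat w+\hat v$ by a seam, and cross the interface by \eqref{cross}. For small $\e$ all these seams have small cost.

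\emph{Step 5: the new hole.} Recenter the last datum at $X(t)=w_{-2}/w_{-1}$. The seams preserve the periods, so by Lemma \ref{lem:cons} the result is balanced. Its storage comes from the two quantities estimated at the end of Step 2. Its constant coefficient is as small as we wish, by the choice of $\lambda(x)$ and the smallness of the changes in Steps 3 and 4. Remove this coefficient by Lemma \ref{lem:adjust} and a seam on $3<|\zeta|<4$.

With $\e$ now fixed, apply Lemma \ref{lem:ring} twice. Outside the lens it changes the circulation of \eqref{input} to the value required by Lemma \ref{lem:real}. On $1<|\zeta|<2$ it removes the circulation.

Since $U/\rho\ge N$, \eqref{output} and \eqref{small} show that the remaining datum satisfies Lemma \ref{lem:multi} in the units $(\rho,U)$. By \eqref{gain}, its filling has $\cost_p\le\eta/2$. All other holes can be made to contribute less than $\eta/2$. The bounds on $\cost$ and $\omega$ follow because all parameters were chosen uniformly.
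\end{proof}

\section{Proof of the main proposition}\label{sec:mainproof}

A standard datum need not be smooth, centered or torque-free. We arrange these properties with parameters independent of $\e$, and then apply Proposition \ref{prop:centered}.

\emph{Smoothing.} Mollify $w$ and $L$ over a time $\lambda/\e$, with a one-sided kernel whose moments of orders $1,\dots,6$ vanish. The error is $O(\lambda^7)$ in $\|\cdot\|_{\e/\lambda}$, and the same holds for $T(w)=\dot L$. Truncate the Laurent series at a high degree. Use Lemma \ref{lem:adjust} to restore the periods $(0,0,0,\dot L)$, now with the mollified $L$. Since $n_0=3$ and $\lambda^7\ll\lambda^6$, a seam on $0.8<|z|<0.9$ joins the old datum to the new one at small cost. So we may assume that $w$ is a Laurent polynomial and that $|\partial_t^j(w,L)|\le C_j\e^j$.

\emph{Centering.} The map $(z_1,z_2,z_3)\mapsto(\sum z_j,\sum z_j^{-1},\sum|z_j|^2)$ is a submersion at an equilateral triangle inscribed in $|z|=\frac12$. This is seen from the variations $\delta z_j=1,z_j,z_j^2$. Hence, for a large fixed $\gamma$, we can choose $z_j(t)$ within $10^{-3}$ of its vertices such that
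\begin{equation}\label{triple}
\sum z_j=0,\qquad\frac\gamma{2\pi i}\sum\frac1{z_j}=w_0,\qquad-\frac\gamma2\sum|z_j|^2=L+\text{const}.
\end{equation}
For a large integer $l$, put
\[
\tilde w=w+z^{-l}\Big(\frac\gamma{2\pi i}\sum_j\frac{z_j^l}{z-z_j}+Q(z)\Big).
\]
This function has a point vortex of circulation $\gamma$ at each $z_j$. Choose the polynomial $Q$ of degree at most $5$, by Hermite interpolation, so that the regular part of $\tilde w^{z_j}$ has value $0$ and derivative $1$ at the vortex. Then $\|Q\|_\e\le Cl^C(0.51)^l$, so $\|\tilde w-w\|_\e\to0$ on $0.7<|z|<0.8$ as $l\to\infty$. For large $l$ the periods of $w$ and $\tilde w$ agree there. Fix such an $l$ and join them at small cost.

By the residue theorem, \eqref{triple} and Lemma \ref{lem:cons}, the datum $\tilde w$ on $\frac18<|z|<\frac14$ is centered and has zero torque. It is strongly nondegenerate, because multiplication by a nonzero affine function cannot remove its three poles $z_j$. For small $\e$, Proposition \ref{prop:centered} fills it with $\cost_p$ as small as we wish. Lemma \ref{lem:core} fills the three vortices at arbitrarily small cost. This proves Proposition \ref{prop:main}.\qed

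\section{Proof of the main theorem}\label{sec:final}

For compactly supported $u\in C_tW^{1,p}$ with $p\ge\frac43$, the vorticity equation is equivalent to \eqref{euler}. Solutions with disjoint supports can be added, and their energies add.

\subsection{An energy reservoir}

\begin{lemma}\label{lem:res}
Let $g\ge0$ range over a set of functions on $\R$ with uniform bounds on $g$ and on each derivative, and let $\delta>0$. For each $g$ there is a solution supported in $B_\delta$ whose energy satisfies $|E-g|\le\delta$. Its vorticity is continuous and uniformly bounded in $L^p$ for each $p<\frac32$.
\end{lemma}
\begin{proof}
\emph{The background.} Let $\mathcal D$ be the image of the unit disc under $f(\zeta)=\zeta+\zeta^3/10$. Its Schwarz function $S=f(1/f^{-1})$ is odd, has real coefficients, and has a triple pole at $0$ as its only singularity in $\mathcal D$. The flow of $w^h=iS$, $\Omega=1$, vanishes on $\partial\mathcal D$. Extended by zero, it is a steady solution away from $0$. At $0$ the datum is centered, torque-free and strongly nondegenerate, so Proposition \ref{prop:centered} fills it. Fix a point $z_*\in\mathcal D$ outside this filling at which the Wronskian of $w^h$ does not vanish.

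\emph{The reservoir.} Let $M=13$, $d(t)=d_0e^{\Lambda g(\tau t)}$, $\vartheta_j=\vartheta(t)+2\pi j/M$ and $z_j=de^{i\vartheta_j}$. Put $\Omega=R^{-2}$ and
\[
iw^r=\sum_{j=0}^{M-1}\Big(\frac1{z-z_j}+\frac{e^{2i\vartheta_j}}{(z-z_j)^3}\Big)-\frac Mz+\frac{e^{iM\vartheta}}{z^{M+1}} .
\]
We choose $\e$, $d_0$, $\Lambda$, $R$, $\tau$ in this order, with $\e,\tau$ small and the others large.

Suppose first that $d$ is constant. By reflection symmetry each pole has zero torque in its own frame. The central pole is balanced by rotational symmetry. Balance at $z_j$ is one real affine equation for $\dot\vartheta$, with solution $\dot\vartheta=\Omega+O(d^{-2})$.

We keep this equation, with $\vartheta(0)=0$, for variable $d$. Add a polynomial $v=O(\tau)$ such that $v\,dz$ is $M$-fold symmetric, $v=O(z^M)$ at $0$, and $v=\dot de^{-i\vartheta_j}+O((z-z_j)^3)$ at $z_j$. All poles of $w^r+v$ are then balanced and torque-free in their own frames. By Lemma \ref{lem:cons} and the residue theorem, its periods outside the polygon are $(0,0,0,\dot\ell)$ with $\ell=-\pi Md^2$.

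On a unit annulus about each pole, the datum differs from its principal part by $O(1/d_0)+O(\tau)$. Join the two by a seam, and fill the principal part by Proposition \ref{prop:centered}. We fix $\e\le\e_{4/3}$ small enough for these two families of principal parts and for $w^h$. Their time derivatives satisfy the required bounds once $d_0,R$ are large and $\tau$ is small.

\emph{Insertion.} Move $z_*$ to the origin and dilate the background by $R$, keeping its energy fixed. In the original units of the background, $w^r=O(R^{-M})$ at the rate $R^2$ on fixed annuli about $z_*$, and $\ell=O(R^{-2})$ at the rate $\tau R^2$. As the Wronskian is nonzero, adding a combination of $z^{-3}$ and $z^{-4}$ changes $(w^2)_{-1}$ and $(w^2)_{-2}$ by an invertible linear map of its coefficients. So there are such combinations $s_1=O(\tau)$ and $s_2=O(R^{-M})$ for which
\[
w^h+s_1\qquad\text{and}\qquad w^h+s_1+s_2+w^r
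\]
both have periods $(0,0,0,\dot\ell)$.

Join $w^h$ to the first by a seam with storage $\ell$. Join the first to the second by a seam of rate $R^2$, which is possible because $M>12$. Finally, in the units of the reservoir, join the second to $w^r+v$ on a fixed annulus surrounding the polygon. There $w^r$ is nondegenerate, and the mismatch is $O(1/R)+O(\tau)$. All three seams have arbitrarily small cost in their respective units. Close all holes by Corollary \ref{cor:close}.

\emph{The energy.} The resulting solution differs from $\bar w^r$, restricted to the complement of the unit discs about the poles, by a field whose $L^2$ norm is bounded independently of $\Lambda$. The total circulation of $w^r$ is zero. Hence, with $c_M=2\pi(M+M^2)$,
\[
\|u(t)\|_{L^2}=\big(c_M\Lambda g(\tau t)\big)^{1/2}+O(1),
\]
uniformly in $\Lambda$. Rescale time by $\tau$ and space by $(\tau^2/c_M\Lambda)^{1/4}$. The energy becomes $g+O(\Lambda^{-1/2})$, and the support has radius $O(\tau^{1/2}R)$.
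\end{proof}

\subsection{The exact energy}
Dyadic one-sided mollification decomposes a bounded H\"older function as
\begin{equation}\label{atoms}
f(t)=\sum_{j\ge0}b_jg_j(2^jt),\qquad b_j=C\inf_\beta2^{-j\beta}K_\beta .
\end{equation}
Here $K_\beta$ are any given upper bounds for $\|f\|_{C^{0,\beta}}$, and the $g_j$ lie in a fixed set $\cG$ of functions with $|g|\le1$ and uniform bounds on each derivative.

Fix $\beta<1$ and $\eta>0$. We claim that for each $g\in\cG$ there is a solution with energy $2+g-f$, where $\|f\|_{C^{0,\beta}}\le\eta$. Its support, its vorticity in each $L^p$ with $p<\frac32$, and $f$ in each $C^{0,\beta'}$ with $\beta'<1$, are bounded uniformly in $g$.

To see this, apply Lemma \ref{lem:res} to $2+g$. The resulting energy $E$ is bounded in every $C^{0,\beta'}$, $\beta'<1$, by Lemma \ref{lem:energy}. Take $k$ disjoint copies, delayed by $i\lambda/k$ for $0\le i<k$ and dilated in space so that their energies are divided by $k$. As $k\to\infty$, the total energy converges in $C^{0,\beta}$ to the average of $E$ over $[t-\lambda,t]$. This average is within $C(\lambda+\delta/\lambda)$ of $2+g$ in $C^1$. Choosing $\lambda$, $\delta$, $k$ in this order proves the claim.

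Let $1<p_1<p_2<\dots\to1+\frac\alpha2$. For each $i$, use the claim with $\beta>2p_i-2$ and with $\eta$ so small that the coefficients \eqref{atoms} of the error $f$ satisfy
\begin{equation}\label{contract}
\sum_jb_j^{1/4}\le\frac12,\qquad\sum_jb_j^{1/2}2^{j(p_i-1)}\le\frac12 .
\end{equation}
The second sum is finite for every exponent $p<\frac32$ in place of $p_i$. We call these solutions \emph{tiles of type $i$}. Given a term $b\,g(t/\tau)$ with $\tau\le1$, rescale a tile to have energy $b(2+g-f)(t/\tau)$. It has support radius at most $C_ib^{1/4}$ and satisfies $\|\omega\|_p^p\le C_{i,p}b^{1/2}\tau^{1-p}$.

Extend $e$ by constants to $\R$ and let $0<\mu\le\frac12\min e$. By mollification and Lemma \ref{lem:res}, there is a solution supported in $B_\delta$ whose energy $E_0$ satisfies $\|e-\mu-E_0\|_\infty\le\delta$. The remainder $f_0=e-\mu-E_0$ lies in $C^{0,\beta}$ for every $\beta<\alpha$. Apply \eqref{atoms} to $f_0(\tau_0\,\cdot)$ with $\tau_0$ small. This writes $f_0$ as a sum of terms $b\,g(t/\tau)$ with
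\[
A_0:=\sum b^{1/4}\le C\delta^{1/4},\qquad S_0(p):=\sum b^{1/2}\tau^{1-p}<\infty\quad\text{for }p<1+\tfrac\alpha2 .
\]

Assign a tile to each term, decompose its error by \eqref{atoms}, and repeat. Let $A_k$ and $S_k(p)$ be the corresponding sums in generation $k$. By \eqref{contract}, a generation of tiles of type $i$ halves $A_k$ and $S_k(p_l)$ for $l\le i$, and keeps all $S_k(p_l)$ finite. Start with type $1$. Pass from type $i$ to type $i+1$ once
\[
C_{i+1}A_k\le2^{-i}A_0\qquad\text{and}\qquad C_{i+1,p_l}S_k(p_l)\le2^{-i}\quad(l\le i).
\]
The radii of all tiles then sum to $O(\delta^{1/4})$, so the tiles can be placed disjointly in a small ball. Their sum converges in $C_tW^{1,p}$ for every $p<1+\frac\alpha2$. It thus converges in $C_tL^2$ and solves \eqref{euler}.

The errors telescope. Together with the first solution, the total energy is $e-\mu+2\sum b$, where the sum runs over all generations and is $O(\delta)$. For small $\delta$, add a disjoint smooth steady radial flow with energy $\mu-2\sum b>0$. We obtain a solution with energy exactly $e$, supported in any prescribed ball, with $\omega\in C_tL^p$ for $1<p<1+\frac\alpha2$.

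\subsection{Hardy spaces and conclusion}
Fix an integer $K\ge2(1/p_0-1)$, $K\ge1$. Take a solution as above with small support and with energy $e/((K+1)2^{K+1})$. Add $K+1$ disjoint copies of it, arranged symmetrically under the rotation by $2\pi/(K+1)$. For the sum, $\int z^j\bar z^l\omega=0$ whenever $j\ne l$ and $j+l\le K$. The mirror solution, with vorticity $-\omega(\bar z)$, therefore has the opposite moments up to order $K$.

For $0\le j<2^{K+1}$, place at the point $jh$ this sum or its mirror image, according to the parity of the binary digit sum of $j$. Here $h$ is small, but larger than the diameter of the supports. These are Prouhet's signs: they form a product of $K+1$ difference operators, which annihilates polynomials of degree at most $K$. So all moments of the total vorticity up to order $K$ vanish at every time.

A function in $L^q$, $q>1$, with support in $B_1$ and these vanishing moments is a multiple of an $L^q$-atom. Its $H^p$ quasinorm is thus at most $C\|\cdot\|_{L^q}$ for $p_0\le p\le1$; see \cite[Chapter III]{S}. Applied to $\omega(t)$ and $\omega(t)-\omega(s)$, this completes the proof of (i), (iii) and (iv). Property (ii) follows by testing \eqref{euler} with compactly supported divergence-free fields that equal a translation or a rotation on $B_1$.

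Given two profiles, choose all parameters from bounds valid for both. Their extensions agree on $(-\infty,t_0]$ and every step is causal, so the two solutions agree on $[0,t_0]$. This proves Theorem \ref{thm:main}.\qed

\end{document}
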